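\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{e\,\arabic{section}.\arabic{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}

\title{Classification of pairs of self-adjoint operators\\
with bounded commutator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(S,T)$ and $(S',T')$ be two pairs of self-adjoint operators, bounded
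or not, whose commutators have norm at most $h$. We show that the distance
between their unitary orbits is determined, up to an absolute factor and
an error of order $\sqrt h$, by two invariants: the Fredholm index of
$S+iT-\la$, which need not vanish, and a function which counts the states
lying in a region of the plane. In particular, these invariants classify
pairs with bounded commutator up to unitary equivalence and bounded
perturbation.

Two applications are given. Every such pair with compact resolvent is
within $C\sqrt h$ of the direct sum of a commuting pair and a finite
multiple of a Schr\"odinger pair. If $[S,T]=i(1+K)$ on an infinite
dimensional space and the singular values of $K$ are $O(j^{-1/2})$, then
$(S,T)$ is a bounded perturbation of a multiple of the Schr\"odinger pair.
This rate of decay is optimal.
\end{abstract}

\section{Introduction}

Let $S$ and $T$ be self-adjoint operators on a separable Hilbert space, not
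necessarily bounded, and suppose that their commutator has norm at most
$h$. Given a second such pair $(S',T')$, one would like to know how small
$$
\|USU^*-S'\|\qquad\text{and}\qquad \|UTU^*-T'\|
$$
can be made by a unitary $U$. In other words, one asks for the distance
between the unitary orbits of two almost normal operators. For unbounded
operators the first question is whether this distance is finite.

Two cases have been studied at length. If both pairs commute, the distance
is comparable to a matching distance between spectral multiplicities; see
Azoff and Davis (\cite{AD}), Bhatia, Davis and McIntosh (\cite{BDM}) and
Davidson (\cite{D2}). If one only asks for \emph{some} commuting pair near
$(S,T)$, one has the problem of Halmos (\cite{Ha}). Lin (\cite{L1}) solved
it for matrices. Kachkovskiy and Safarov (\cite{KS}) proved the sharp bound
$C\sqrt h$ for bounded operators with no index obstruction. Neither case
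compares two pairs whose index is nonzero. The Brown--Douglas--Fillmore
theorem (\cite{BDF}; see \cite{BD} for a quantitative version) allows a
nonzero index, but it concerns bounded operators with compact commutator.
There are also uniqueness theorems for almost multiplicative maps from
$C(X)$ into simple $C^*$-algebras (\cite{GL}, \cite{L2}). In these $X$ is
compact, and the tolerance depends on the spectral distribution.

The basic pair with nonzero index is the Schr\"odinger pair $(x,-i\,d/dx)$.
Haagerup and R\o rdam (\cite{HR}) proved that its infinite multiple is a
bounded perturbation of a commuting pair, and that the infinite multiples
for different values of Planck's constant are bounded perturbations of one
another. Gao (\cite{Ga}) and Gerhold and Shalit (\cite{GS}) extended this
to more variables. Infinite multiplicity is essential in these results. For
pairs with compact resolvent, Manuilov (\cite{M}) constructed an integer
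invariant which separates the Schr\"odinger pair from commuting pairs. To
our knowledge no complete invariant was known, nor was it known which pairs
are bounded perturbations of the Schr\"odinger pair.

In this paper we solve the problem for all pairs, with absolute constants.
Besides the index, the only invariant is the number of states in a region
of the plane, taken up to bounded displacement. No condition is imposed on
the spectrum, the multiplicity or the index. Two extensions of the
Stone--von Neumann theorem follow. The first is a normal form for all pairs
with bounded commutator and compact resolvent. The second says exactly how
fast the singular values of an error in the Heisenberg relation must decay
for the error always to be removable by a bounded perturbation. We treat
two operators only; longer tuples are not considered.

The proof uses the theorem of \cite{KS} to show that two pairs with the
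same invariants become close after a commuting pair is added to each. The
added summand is then absorbed into a large commuting summand cut out of
the given pairs. This way of passing from stable uniqueness to uniqueness
is a technique of Gong and Lin (\cite{GL}) and Lin (\cite[Section 4]{L2}).
Here it has to be carried out uniformly over the plane, for multiplicities
which may be zero in one region and infinite in another.

Section 2 fixes the notation and Section 3 states the results. The
classification theorem is proved in Section 4, the normal form in Section
5, and the theorem on the Heisenberg relation in Section 6.

\section{Notation}

(1) Hilbert spaces are separable unless stated otherwise. We identify
$\R^2$ with $\C$. The open disc with center $\la$ and radius $\rho$ is
$\Delta(\la,\rho)$, the area of $\Om$ is $|\Om|$, and
$\Om^\rho=\{z:\dist(z,\Om)<\rho\}$. For monotone functions $d,d'$ from
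bounded Borel sets to $[0,\infty]$, we write $d\le_\rho d'$ if
$d(\Om)\le d'(\Om^\rho)$ for all $\Om$.

\smallskip\noindent
(2) A \emph{pair} $a=(S,T)$ consists of two self-adjoint operators on a
Hilbert space $H_a$. The \emph{conjugate pair} $\bar a$ consists of the
same operators on the conjugate space. A pair $n=(X,Y)$ is \emph{commuting}
if it has a joint spectral measure, denoted by $\Om\mapsto\chi_\Om$. It is
a \emph{lattice pair} if this measure is supported on $\Z^2$. Rounding
turns any commuting pair into a lattice pair and moves each operator by at
most $1/2$.

\smallskip\noindent
(3) Let $a=(S,T)$ and $b=(S',T')$. For a bounded $Z:H_a\to H_b$ put
$$
L(Z)=\max\{\|S'Z-ZS\|,\ \|T'Z-ZT\|\},
$$
with $L(Z)=\infty$ unless $Z$ maps $\Dom S$ into $\Dom S'$ and $\Dom T$
into $\Dom T'$. Equivalently, $L(Z)$ is the least $L$ such that
$\|e^{isS'}Z-Ze^{isS}\|\le L|s|$ and $\|e^{isT'}Z-Ze^{isT}\|\le L|s|$ for
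all $s$. One has $L(Z^*)=L(Z)$ and
$L(Z_1Z_2)\le L(Z_1)\|Z_2\|+\|Z_1\|L(Z_2)$. If $G\ge\ep>0$, then
$L(G^{-1/2})\le\ep^{-3/2}L(G)$.

\smallskip\noindent
(4) We write $a\approx_r b$ if there is a unitary $U:H_a\to H_b$ with
$L(U)\le r$, and $\dist(a,b)\in[0,\infty]$ is the infimum of these $r$. We
write $b\precsim_r a$ if there is an isometry $U:H_b\to H_a$ with
$L(U)\le r$. In that case the off-diagonal corners of $S$ and $T$ with
respect to $UU^*$ have norm at most $r$. Deleting them leaves two pairs,
the \emph{compressions} of $a$ to the range of $U$ and to its complement.
The first is within $r$ of $b$. If $b'$ is the second, then
\begin{equation}\label{esplit}
a\approx_{2r} b\oplus b'.
\end{equation}

\smallskip\noindent
(5) An \emph{$r$-dilation} of $a$ is an isometry $V:H_a\to H_n$ with
$L(V)\le r$, where $n=(X,Y)$ is a commuting pair. Its \emph{counting
function} is
$$
d_V(\Om)=\rank 1_{(1/2,1]}(V^*\chi_\Om V).
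$$
This is the supremum of the dimensions of the subspaces whose unit vectors
satisfy $\|\chi_\Om V\xi\|^2>1/2$. One may replace $V^*\chi_\Om V$ by
$\chi_\Om VV^*\chi_\Om$ in the definition.

\smallskip\noindent
(6) Suppose that $a$ has an $r$-dilation. Put $N=X+iY$, and $A=A_a=S+iT$ on
$\Dom S\cap\Dom T$. By (\ref{esplit}), $A$ is a direct summand of a bounded
perturbation of $N$. So $A$ is closed and densely defined, and $A^*=S-iT$
on the same domain. For unit vectors $\xi$ in this domain,
\begin{equation}\label{eloc}
\|(A-\la)\xi\|\ \text{ and }\ \|(A-\la)^*\xi\|\ \text{ are within $2r$ of }\
\|(N-\la)V\xi\|.
\end{equation}
Let $m_a(\la)\in[0,\infty]$ be the infimum of the union of the essential
spectra of $|A-\la|$ and $|(A-\la)^*|$. Then $A-\la$ is Fredholm exactly
when $m_a(\la)>0$, and we denote its index by $\ind_a(\la)$. We have
$m_{a\oplus b}=\min\{m_a,m_b\}$, $m_{\bar a}=m_a$ and
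$\ind_{\bar a}=-\ind_a$. A linear homotopy shows that, if $a\approx_\rho b$,
\begin{equation}\label{eind}
m_b\ge m_a-2\rho,\quad\text{and}\quad
\ind_a(\la)=\ind_b(\la)\ \text{ whenever }m_a(\la)>2\rho.
\end{equation}
We call $a$ \emph{discrete}, or say that it has compact resolvent, if
$(1+A^*A)^{-1}$ is compact. Equivalently, $m_a\equiv\infty$. The index is
then a single integer.

\smallskip\noindent
(7) A pair is \emph{$h$-commuting} if
$$
\|e^{isS}e^{itT}-e^{itT}e^{isS}\|\le h|st|\qquad\text{for all }s,t\in\R,
$$
and it has \emph{bounded commutator} if this holds for some $h$. For
bounded operators the condition says that $\|[S,T]\|\le h$. In general it
is the integrated form of that inequality, as the Weyl relation is the
integrated form of the Heisenberg relation. It says that $e^{isS}$
preserves $\Dom T$ and that $\|e^{isS}Te^{-isS}-T\|\le h|s|$.

The space $\Dom S\cap\Dom T$ is then dense, by Lemma \ref{Ldil} and (6).
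Weak differentiation at $s=0$ shows that the form
$\langle T\xi,S\eta\rangle-\langle S\xi,T\eta\rangle$ on this space is
given by an operator $[S,T]$ of norm at most $h$, and that
\begin{equation}\label{eduh}
e^{isS}Te^{-isS}-T=i\int_0^se^{iuS}[S,T]e^{-iuS}\,du .
\end{equation}
The same holds with $S$ and $T$ exchanged.

\smallskip\noindent
(8) For $\hbar>0$ the \emph{Schr\"odinger pair} on $L^2(\R)$ is
$\sigma_\hbar=(\sqrt\hbar\,x,\,-i\sqrt\hbar\,d/dx)$. It is discrete, with
commutator $i\hbar$ and index $1$. We write $k\sigma_\hbar$ for the sum of
$k$ copies of $\sigma_\hbar$ if $0\le k\le\infty$, and for the sum of $|k|$
copies of $\bar\sigma_\hbar$ if $k<0$.

\section{The main results}

\subsection{The distance between unitary orbits}

\begin{Def}\label{Dcount}
Fix $h>0$ and put $g(t)=(2\pi h)^{-1/4}e^{-t^2/4h}$. For an $h$-commuting
pair $a=(S,T)$ and a bounded Borel set $\Om\subset\R^2$, define
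$$
E_a(\Om)=\int_\Om g(x-S)\,g(y-T)^2\,g(x-S)\,dx\,dy,\qquad
d_a(\Om)=\rank 1_{(1/2,1]}(E_a(\Om)).
$$
\end{Def}

The operator measure $E_a$ describes a measurement of $S$ followed by one
of $T$, each with accuracy $\sqrt h$. Thus $d_a(\Om)$ is the number of
states which are found in $\Om$ with probability greater than $1/2$. By
Lemma \ref{Lweyl}, the particular measurement matters only up to
displacements of order $\sqrt h$.

\begin{Def}\label{Ddist}
For $h$-commuting pairs $a$ and $b$, put
$$
\delta(a,b)=\inf\{\rho>0: d_a\le_\rho d_b\ \text{ and }\ d_b\le_\rho d_a\}.
$$
Let $\kappa(a,b)$ be the supremum of $\min\{m_a(\la),m_b(\la)\}$ over those
$\la$ for which $\ind_a(\la)$ and $\ind_b(\la)$ are both defined and are
different. If there is no such $\la$, put $\kappa(a,b)=0$.
\end{Def}

\begin{thm}\label{TM}
There is an absolute constant $C$ such that, for every $h>0$ and any two
$h$-commuting pairs $a$ and $b$,
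\begin{align}
\dist(a,b)&\le C\big(\sqrt h+\delta(a,b)+\kappa(a,b)\big),\label{eM1}\\
\delta(a,b)+\kappa(a,b)&\le C\big(\sqrt h+\dist(a,b)\big).\label{eM2}
\end{align}
\end{thm}

\begin{Cor}\label{CM}
Two $h$-commuting pairs $a$ and $b$ are unitarily equivalent up to a
bounded perturbation if and only if $\delta(a,b)$ and $\kappa(a,b)$ are
finite. If both are discrete, this holds if and only if they have the same
index and $\delta(a,b)<\infty$.
\end{Cor}

\begin{Remark}
None of the three terms in (\ref{eM1}) can be omitted. For $\sigma_1$ and
$\bar\sigma_1$ one has $\delta=0$ and $\kappa=\infty$. For $\sigma_1$ and
$\sigma_2$ one has $\kappa=0$ and, by Lemma \ref{Lzak}, $\delta=\infty$. If
$S+iT$ is a matrix which is not unitarily equivalent to its transpose, then
$\delta(a,\bar a)=\kappa(a,\bar a)=0$ while $\dist(a,\bar a)>0$. Scaling
this example shows that the order $\sqrt h$ is sharp.
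\end{Remark}

\subsection{A normal form for discrete pairs}

The Stone--von Neumann theorem describes the pairs with scalar commutator.
Up to a bounded perturbation, the same building blocks suffice for an
arbitrary bounded commutator.

\begin{thm}\label{TN}
There are absolute constants $C_0$ and $C$ with the following property. If
$h>0$ and $a$ is a discrete $h$-commuting pair of index $k$, then there is
a discrete commuting pair $n$ such that
$$
\dist(a,\ k\sigma_{C_0h}\oplus n)\le C\sqrt h.
$$
\end{thm}

\begin{Cor}\label{CN}
To a pair $k\sigma_\hbar\oplus n$, where $k\in\Z$ and $n$ is discrete and
commuting, attach the measure
$$
\mu(\Om)=\frac{|k|}{2\pi\hbar}\,|\Om|+\rank\chi_\Om .
$$
Two such pairs are at finite distance if and only if $k=k'$ and
$\mu\le_\rho\mu'\le_\rho\mu$ for some $\rho$. An $h$-commuting pair $a$ is
at finite distance from $k\sigma_\hbar\oplus n$ if and only if it is
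discrete of index $k$ and $\mu\le_\rho d_a\le_\rho\mu$ for some $\rho$.
\end{Cor}

With $k=1$ and $H_n=0$, this characterizes the bounded perturbations of the
Schr\"odinger pair among pairs with bounded commutator.

\subsection{Stability of the Heisenberg relation}

Suppose that $[S,T]=i(1+K)$. A small value of $\|K\|$ does not keep the
pair at finite distance from a multiple of $\sigma_1$, as $\sigma_{1+\ep}$
shows. What matters is the decay of the singular values $s_j(K)$.

\begin{thm}\label{TS}
{\rm (1)} Let $a=(S,T)$ be a pair with bounded commutator on an infinite
dimensional space. Suppose that $[S,T]=i(1+K)$, where $K$ is compact and
$s_j(K)=O(j^{-1/2})$. Then $\dist(a,k\sigma_1)<\infty$ for a unique
$k\in\{1,2,\dots,\infty\}$.

{\rm (2)} Let $\ep_j$ decrease to $0$, with $\sup_j\sqrt j\,\ep_j=\infty$.
Then there is a pair $a$ with bounded commutator $[S,T]=i(1+K)$ such that
$s_j(K)=\ep_j$ for all $j$ and $\dist(a,k\sigma_1)=\infty$ for all $k$.
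\end{thm}

Part (1) applies in particular to every Hilbert--Schmidt operator $K$,
whatever its norm.

\section{Pairs with commuting dilations}

We prove Theorem \ref{TM} in a form (Theorem \ref{TU}) which applies to all
pairs with an $r$-dilation. This class is closed under bounded
perturbations and under passing to direct summands. For bounded operators,
dilations of this kind go back to Davidson (\cite{D1}); see also \cite{GS}.

\begin{Lem}\label{Ldil}
Every $h$-commuting pair $a$, with $h>0$, has a $2\sqrt h$-dilation $V$
such that $d_V=d_a$.
\end{Lem}

\begin{proof}
Let $X$ and $Y$ be the coordinate multiplications on $L^2(\R^2,H_a)$ and
put $V\xi(x,y)=g(y-T)g(x-S)\xi$. Then $V$ is an isometry and
$V^*\chi_\Om V=E_a(\Om)$. After a Fourier transform, $X=-i\partial_s$,
$Y=-i\partial_t$ and
\begin{equation}\label{eV}
V\xi(s,t)=\gamma(s)\gamma(t)\,e^{itT}e^{isS}\xi .
\end{equation}
Here $\gamma$ is a real Gaussian with $\|\gamma\|_2=1$,
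$\|\gamma'\|_2=\sqrt h$ and $\|s\gamma\|_2=1/(2\sqrt h)$. The operators
$e^{iuX}$ and $e^{iuY}$ are translations. Hence
\begin{align*}
\|e^{iuX}V-Ve^{iuS}\|&\le|u|\,\|\gamma'\|_2,\\
\|e^{iuY}V-Ve^{iuT}\|&\le|u|\,\|\gamma'\|_2+h|u|\,\|s\gamma\|_2,
\end{align*}
where the last term comes from commuting $e^{iuT}$ past $e^{isS}$.
\end{proof}

Part (i) of the next lemma is the estimate of \cite{BDM}.

\begin{Lem}\label{Lsm}
There is an absolute constant $c_0\ge1$ such that the following hold for
every bounded operator $Z$ between the spaces of two commuting pairs $n$
and $n'$.

{\rm (i)} If $\dist(\Om,\Om')\ge R$, then
$\|\chi'_{\Om'}Z\chi_\Om\|\le c_0L(Z)/R$.

{\rm (ii)} If $n=n'$ and $\Om$ is the union of Borel sets $\Om_j$ at mutual
distance at least $R$, then
$\|\chi_\Om Z\chi_\Om-\sum_j\chi_{\Om_j}Z\chi_{\Om_j}\|\le c_0L(Z)/R$.
\end{Lem}

\begin{proof}
Fix a Schwartz function $\varphi$ on $\R^2$, of integral $1$, whose Fourier
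transform has compact support in the open unit disc. Put
\begin{equation}\label{eZR}
Z_R=\int R^2\varphi(Rs,Rt)\,e^{i(sX'+tY')}Ze^{-i(sX+tY)}\,ds\,dt .
\end{equation}
Then $\|Z-Z_R\|\le R^{-1}L(Z)\int(|s|+|t|)|\varphi|$. If $Z$ is
Hilbert--Schmidt, (\ref{eZR}) multiplies its kernel by a function which
vanishes for $|z-z'|\ge R$. So $\chi'_{\Om'}Z_R\chi_\Om=0$ when
$\dist(\Om,\Om')\ge R$. This extends to every $Z$ by weak continuity on
bounded sets. Both statements follow on replacing $Z$ by $Z-Z_R$.
\end{proof}

\noindent{\bf Convention.}
In this section and the next, a number is \emph{controlled} if it is
bounded in terms of the constants in the hypotheses of the statement being
proved. We write $a\approx b$, $a\precsim b$ and $d\preceq d'$ when
$a\approx_rb$, $a\precsim_rb$ and $d\le_rd'$ hold with a controlled $r$. We
write $d\sim d'$ if $d\preceq d'\preceq d$. A pair is \emph{admissible} if
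it has an $r$-dilation with a controlled $r$. When one of these notions
occurs in a hypothesis, its parameter is one of the given constants.
Multiplying all operators by a positive number multiplies all parameters by
that number, so we are free to rescale.

\begin{Lem}\label{Lweyl}
Let $V$ and $V'$ be $r$-dilations of $a$ and $b$. If $a\precsim_rb$, then
$d_V\le_{12c_0r}d_{V'}$.
\end{Lem}

\begin{proof}
Let $W:H_a\to H_b$ be an isometry with $L(W)\le r$. Put $Z=V'WV^*$ and
$R=12c_0r$, so that $L(Z)\le3r$. Let $\xi$ be a unit vector in the spectral
subspace of $V^*\chi_\Om V$ for $(1/2,1]$. Then $\xi=V^*\chi_\Om V\eta$
with $\|\eta\|\le2$. By Lemma \ref{Lsm},
$$
\|(1-\chi'_{\Om^R})V'W\xi\|=\|(1-\chi'_{\Om^R})Z\chi_\Om V\eta\|\le 1/2 .
$$
Thus $\|\chi'_{\Om^R}V'W\xi\|^2\ge3/4$, and $d_V(\Om)\le d_{V'}(\Om^R)$.
\end{proof}

So the counting function of an admissible pair is well defined up to
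$\sim$, and we denote it by $d_a$. We have $d_{a\oplus b}\sim d_a+d_b$ and
$d_{\bar a}\sim d_a$. For a commuting pair we take $V=1$, so that
$d_n(\Om)=\rank\chi_\Om$. The next lemma is the usual matching argument
(compare \cite{D2}).

\begin{Lem}\label{Lhall}
Let $n$ and $n'$ be commuting pairs. If $d_n\preceq d_{n'}$, then
$n'\approx n\oplus n''$ for a commuting pair $n''$. If $d_n\sim d_{n'}$,
then $n\approx n'$.
\end{Lem}

\begin{proof}
We may assume that both are lattice pairs and that $d_n\le_\rho d_{n'}$.
Choose orthonormal bases $I$ and $I'$ of joint eigenvectors. Call $i\in I$
and $i'\in I'$ adjacent if their eigenvalues are at distance less than
$\rho$. Every finite $F\subset I$ is adjacent to at least $\#F$ elements.

Let $I_0$ consist of the elements of $I$ adjacent to only finitely many
elements. By the marriage theorem (\cite{Hall}), $I_0$ can be matched
injectively to adjacent elements. These lie in eigenspaces of finite
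dimension. Each element of the countable set $I\setminus I_0$ is adjacent
to all basis vectors of an eigenspace of infinite dimension, so the
matching extends to $I$. This proves the first statement. For the second,
apply the Schr\"oder--Bernstein construction to the two injections.
\end{proof}

In the next two lemmas we cut out a commuting summand. Put $R=32c_0$ and
tile the plane by half-open squares $Q$ of side $R$, indexed by $\Z^2$.
Given a $1$-dilation $V$, put $P=VV^*$ and $w(Q)=d_V(Q^R)$. Note that
$c_0L(P)/R\le1/16$.

\begin{Lem}\label{Lsub}
If $V$ is a $1$-dilation, then
$d_V(\Om)\le\sum_{Q\cap\Om\ne\emptyset}w(Q)$ for every bounded Borel set
$\Om$.
\end{Lem}

\begin{proof}
Fix $Q$, and put $E=V^*\chi_{Q^R}V$ and $p=1_{[0,1/2]}(E)$. Since $PV=V$,
$$
\chi_QVp=(\chi_QVp)(Ep)+\chi_QP(1-\chi_{Q^R})Vp .
$$
Hence $\|\chi_QVp\|\le\frac12\|\chi_QVp\|+\frac1{16}$, that is,
$\|\chi_QVp\|\le1/8$. It follows that $\chi_QP\chi_Q$ is within $1/64$ of
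the operator $\chi_QV(1-p)V^*\chi_Q$, whose rank is at most $w(Q)$.

Divide the squares which meet $\Om$ into four classes by the parities of
their indices. Let $G$ be the union of one class and $w_G$ the sum of its
weights. By Lemma \ref{Lsm}(ii), $\chi_GP\chi_G$ is within
$\frac1{64}+\frac1{16}<\frac18$ of an operator of rank at most $w_G$. So
its spectral projection for $(1/8,1]$ has rank at most $w_G$, and the same
is true of $V^*\chi_GV$. Adding over the four classes, we find that
$\|\chi_\Om V\xi\|^2\le\frac12\|\xi\|^2$ on a subspace of codimension at
most $\sum_Gw_G$.
\end{proof}

\begin{Lem}\label{Ldig}
Let $a$ be admissible and put $M=97^2$.

{\rm (i)} $a\approx a_1\oplus n_1$, where $a_1$ is admissible, $n_1$ is
commuting and $d_a\preceq Md_{n_1}$.

{\rm (ii)} $a\approx a_0\oplus n$, where $a_0$ is admissible, $n$ is
commuting and $12\,d_{a_0}\preceq d_n$.
\end{Lem}

\begin{proof}
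(i) We may assume that $a$ has a $1$-dilation $V$. We first select a sparse
family of heavy squares, by a variant of an argument of Chv\'atal and
Lov\'asz (\cite{CL}). Call two distinct squares neighbors if their distance
is less than $3R$. Their indices then differ by at most $3$ in each
coordinate. Color the squares by their indices modulo $4$. There are $16$
colors, and neighbors have different colors. Go through the colors in turn.
At each turn, delete every square of the current color which has an
undeleted neighbor of at least the same weight.

Let $\mathcal F$ be the family of squares which are never deleted. No two
of them are neighbors, since otherwise one of smallest weight would have
been deleted. The neighbor responsible for a deletion either survives or is
deleted at a later turn. So every $Q$ is joined, in at most $16$ steps
between neighbors, to some $\theta(Q)\in\mathcal F$ with
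$w(\theta(Q))\ge w(Q)$. The map $\theta$ moves indices by at most $48$ in
each coordinate, so it is at most $M$-to-one.

For $Q\in\mathcal F$ let $K_Q$ be the spectral subspace of
$\chi_{Q^R}P\chi_{Q^R}$ for $(1/2,1]$. It has dimension $w(Q)$. Let $n_1$
be the commuting pair on $\bigoplus_{Q\in\mathcal F}K_Q$ whose joint
eigenvalue on $K_Q$ is the center of $Q$. Let $J$ be the inclusion of this
space into the space of the dilation. Then $L(J)\le2R$. The sets $Q^R$,
$Q\in\mathcal F$, are at mutual distance at least $R$. So Lemma
\ref{Lsm}(ii) gives $G=J^*PJ\ge\frac12-\frac1{16}$. Therefore
$V^*JG^{-1/2}$ is an isometry with controlled $L$, and
$a\approx a_1\oplus n_1$ by (\ref{esplit}). The pair $a_1$ is admissible
because $a_1\precsim a$. By Lemma \ref{Lsub},
$$
d_V(\Om)\le\sum_{Q\cap\Om\ne\emptyset}w(\theta(Q))\le M\,d_{n_1}(\Om^{100R}).
$$

(ii) Apply (i) to $a$, then to $a_1$, and so on, $l=12M$ times. We obtain
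$a\approx a_l\oplus n$ with $n=n_1\oplus\cdots\oplus n_l$. For each $j$,
$a_l$ is a summand, up to $\approx$, of the pair from which $n_j$ was cut.
So $d_{a_l}\preceq Md_{n_j}$. Adding these gives $l\,d_{a_l}\preceq Md_n$.
Take $a_0=a_l$.
\end{proof}

\begin{Lem}\label{Labs}
Let $e$ be a lattice pair all of whose eigenvalues have infinite
multiplicity.

{\rm (i)} If $a$ is admissible and $d_e\preceq d_a$, then
$a\approx a\oplus e$.

{\rm (ii)} If $b\precsim e$, then $b\oplus e\approx e$.
\end{Lem}

\begin{proof}
(i) Write $a\approx a_1\oplus n_1$ as in Lemma \ref{Ldig}(i). Since $d_e$
takes only the values $0$ and $\infty$, we have $d_e\preceq d_{n_1}$. By
Lemma \ref{Lhall},
$n_1\approx e\oplus n''\cong e\oplus e\oplus n''\approx e\oplus n_1$.

(ii) We have $e\approx b\oplus b'$. Countable direct sums do not increase
the parameter in $\approx$, so
$e\cong e^{(\infty)}\approx(b\oplus b')^{(\infty)}
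\cong b\oplus(b\oplus b')^{(\infty)}\approx b\oplus e$.
\end{proof}

The following is Theorem 1.1 of \cite{KS} for the algebra $B(H)$.

\begin{thm}[Kachkovskiy and Safarov]\label{TKS}
There is an absolute constant $C$ such that the distance from any bounded
operator $B$ on a Hilbert space $H$ to the set of normal operators is at
most
$$
C\Big(\|[B,B^*]\|^{1/2}+\sup_{\la\in\C}\dist(B-\la,GL(H))\Big).
$$
\end{thm}

We need a version of it for admissible pairs, which we obtain by truncation
and a limit. It is related to the existence of localized Wannier bases when
the Chern number vanishes, for which see \cite{MMP} and \cite{Bo}.

\begin{Lem}\label{Lzero}
Let $a$ be admissible, and suppose that $\ind_a(\la)=0$ whenever $m_a(\la)$
exceeds a given constant. Then $a\approx q$ for a commuting pair $q$.
\end{Lem}

\begin{proof}
Rescale so that $L(V)\le1/2$ and the given constant is at most $1$. Round
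the commuting pair $n=(X,Y)$ of the dilation to a lattice pair, and replace
$a$ by $(V^*XV,V^*YV)$. Then $L(V)\le1$ and $A=V^*NV$. By (\ref{eind}),
$\ind_a(\la)=0$ whenever $m_a(\la)>3$.

Let $\Sigma$ be the union of the squares $Q$ with $w(Q)=\infty$. Let $e$ be
the lattice pair whose eigenvalues are the points of $\Sigma\cap\Z^2$, each
with infinite multiplicity. Then $d_e\preceq d_a$, so $a\approx a\oplus e$.
By Lemma \ref{Lsub},
\begin{equation}\label{eess}
\|\chi_\Om V\|_{\rm ess}^2\le1/2\qquad
\text{if $\Om$ is bounded and disjoint from }\Sigma .
\end{equation}

\emph{Step 1: truncation.} Fix a smooth odd function $\tau$ with
$\tau(x)=x$ on $[-1,1]$, $0\le\tau'\le1$ and $\tau'$ compactly supported.
For $t\ge1$ put $\tau_t(x)=t\tau(x/t)$, and apply $\tau_t$ to points of the
plane coordinatewise. Put $N_t=\tau_t(N)$ and $A_t=V^*N_tV$. We can write
$\tau(x)=\int\psi(s)(e^{isx}-1)s^{-1}ds$ with $\psi$ integrable. Hence
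$[\tau_t(X),P]$ and $[\tau_t(Y),P]$ have norm at most an absolute constant
$c_1\ge1$. So $V$ is a $c_1$-dilation of the pair $a_t$ of real and
imaginary parts of $A_t$, with commuting pair $(\tau_t(X),\tau_t(Y))$. Also
$$
[A_t^*,A_t]=V^*N_t(1-P)N_t^*V-V^*N_t^*(1-P)N_tV
$$
has norm at most $4c_1^2$. Put $\rho=10c_1$. We claim that
\begin{equation}\label{etrunc}
A_j-\la\ \text{ is Fredholm of index $0$ if }\
\dist(\la,\Sigma)\ge\rho\ \text{ and }\ |\la|\le j-\rho .
\end{equation}

Let $\Delta=\Delta(\la,\rho)$. For $t\ge j$ the map $\tau_t$ sends the
complement of $\Delta$ into itself. By (\ref{eess}), every weakly null
sequence of unit vectors satisfies
$\liminf\|(1-\chi_\Delta)V\xi_i\|\ge1/\sqrt2$. So (\ref{eloc}) gives
$$
m_{a_t}(\la)\ge\rho/\sqrt2-2c_1>0,\qquad m_a(\la)\ge\rho/\sqrt2-2>3 .
$$
Thus $A-\la$ has index $0$. Since $t\mapsto A_t$ is norm continuous, the
index of $A_t-\la$ is constant for $t\ge j$. The index is locally constant
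in the gap topology (\cite[IV, Theorem 5.17]{Ka}). So it remains to show
that $A_t\to A$ in that topology. Put
$$
D=\begin{pmatrix}0&A^*\\A&0\end{pmatrix},\qquad
D_t=\begin{pmatrix}0&A_t^*\\A_t&0\end{pmatrix},
$$
and let $V$, $|N|$ and $|N_t|$ act diagonally. For every $z$ we have
$|z-\tau_t(z)|\le|z|\,|\tau_t(z)|/t$, because the left side vanishes unless
$|\tau_t(z)|\ge t$. The resolvent identity and (\ref{eloc}) now give
\begin{align*}
\|(D_t-i)^{-1}-(D-i)^{-1}\|
&\le t^{-1}\,\big\||N_t|V(D_t+i)^{-1}\big\|\,\big\||N|V(D-i)^{-1}\big\|\\
&\le3(1+2c_1)/t .
\end{align*}
This proves (\ref{etrunc}).

\emph{Step 2: bounded commuting pairs.} For an integer $j\ge1$, let $f_j$
be the lattice pair with eigenvalues
$$
\{v\in\Z^2:\ |v|\le\|A_j\|+j+\rho+2,\ \text{ and }\
v\in\Sigma\text{ or }|v|\ge j\},
$$
each of infinite multiplicity. For $v\in\Sigma$ we use the same eigenspace
as for $e$. Put $B_j=A_j\oplus A_{f_j}$.

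Suppose that $\la$ is farther than $\rho+2$ from these eigenvalues. Then
either $|\la|>\|A_j\|$ or (\ref{etrunc}) applies, so $B_j-\la$ is Fredholm
of index $0$. For any other $\la$, the operator $B_j-\la$ is within
$\rho+2$ of an operator whose kernel and cokernel both have infinite
dimension. By the polar decomposition, an operator $B$ with
$\dim\ker B=\dim\ker B^*$ is a limit of invertible operators. So Theorem
\ref{TKS}, followed by rounding, gives lattice pairs $q_j$ whose operators
are within an absolute constant of those of $a_j\oplus f_j$.

Let $n_j$ be the sum of $f_j$ and the rounding of $(\tau_j(X),\tau_j(Y))$.
The isometries $U_j=V\oplus1:H_{q_j}\to H_{n_j}$ have range projections
$P\oplus1$, and $L(U_j)$ is bounded by an absolute constant. For each fixed
$v\in\Z^2$ and all large $j$, the eigenspace of $n_j$ at $v$ is the
eigenspace $K_v$ of $n\oplus e$.

\emph{Step 3: the limit.} Fix a free ultrafilter $\omega$ on the positive
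integers, and let $H_{j,v}$ be the eigenspaces of $q_j$. Consider the
closed subspaces
$$
\mathcal H=\bigoplus_{v}\prod_\omega H_{j,v}\subset\prod_\omega H_{q_j},
\qquad
\mathcal K=\bigoplus_{v}K_v^{\,\omega}\subset\prod_\omega H_{n_j}
$$
of the Hilbert space ultraproducts. Let $q$ and $n_\omega$ be the lattice
pairs on $\mathcal H$ and $\mathcal K$ which act by $v$ on the summand with
index $v$. By Lemma \ref{Lsm}(i), the ultraproduct of the $U_j$ maps
$\mathcal H$ into $\mathcal K$, and its adjoint maps $\mathcal K$ into
$\mathcal H$. We obtain an isometry $U:\mathcal H\to\mathcal K$. By the
description of $L$ through unitary groups, $L(U)$ is controlled.

The matrix entries $\chi_v\mathcal P\chi_{v'}$ of $\mathcal P=UU^*$ are the
ultrapowers of those of $P\oplus1_{H_e}$. Hence the subspace
$K=\bigoplus_vK_v$ of constant vectors reduces $\mathcal P$, and
$\mathcal P|_K=P\oplus1_{H_e}$. Replace $\mathcal K$ by a separable
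subspace which contains $K$ and reduces the countably many projections
$\chi_v^{n_\omega}$ and $U\chi^q_vU^*$. Replace $\mathcal H$ by the inverse
image of this subspace under $U$. By (4) of Section 2,
$$
q\approx a\oplus e\oplus b,
$$
where $b$ is the compression of $n_\omega$ to
$H_b=\mathcal P(\mathcal K\ominus K)$.

The ultrapower of a compact operator vanishes on the orthogonal complement
of the constant vectors. So, by (\ref{eess}), $\chi_F\mathcal P\chi_F$ has
norm at most $1/2$ on $\mathcal K\ominus K$ for each finite
$F\subset\Z^2\setminus\Sigma$. Let $W:H_b\to\mathcal K$ be the inclusion.
Letting $F$ increase, we get $G=W^*\chi_\Sigma W\ge1/2$. Since
$L(\chi_\Sigma)=0$, the isometry $\chi_\Sigma WG^{-1/2}$ has controlled
$L$. It maps into the part of $n_\omega$ over $\Sigma$, which is unitarily
equivalent to a summand of $e$. Thus $b\precsim e$. By Lemma \ref{Labs},
$q\approx a\oplus e\oplus b\approx a\oplus e\approx a$.
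\end{proof}

In particular, $a\oplus\bar a\approx q$ for some commuting pair $q$
whenever $a$ is admissible.

\begin{thm}\label{TU}
Let $a$ and $b$ be admissible pairs with $d_a\sim d_b$. Suppose that
$\ind_a(\la)=\ind_b(\la)$ whenever $m_a(\la)$ and $m_b(\la)$ both exceed a
given constant. Then $a\approx b$.
\end{thm}

\begin{proof}
By Lemma \ref{Ldig}(ii) there are lattice pairs $n$ and $n'$ such that
$$
a\approx a_0\oplus n,\qquad b\approx b_0\oplus n',\qquad
12\,d_{a_0}\preceq d_n,\qquad 12\,d_{b_0}\preceq d_{n'} .
$$
Then $d_{n'}\preceq d_b\sim d_a\preceq2d_n$, and likewise
$d_n\preceq2d_{n'}$. In particular $6\,d_{b_0}\preceq d_n$. Also, every
eigenvalue of infinite multiplicity of $n'$ is at a controlled distance
from one of $n$. Since $m_n(\la)$ is the distance from $\la$ to the set of
such eigenvalues, $m_{n'}\ge m_n-C$ with $C$ controlled.

Let $e$ be the part of $n$ on its eigenspaces of infinite dimension, so
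that $m_e=m_n$. Put
$$
p=\bar a_0\oplus b_0\oplus e .
$$
If $m_p(\la)$ exceeds a large enough controlled constant, then $m_{a_0}$,
$m_{b_0}$, $m_n$ and $m_{n'}$ are all large at $\la$. Normal Fredholm
operators have index $0$. So (\ref{eind}) and the hypothesis give
$$
\ind_{a_0}(\la)=\ind_a(\la)=\ind_b(\la)=\ind_{b_0}(\la).
$$
Thus $\ind_p(\la)=0$. By Lemma \ref{Lzero}, each of $p$,
$a_0\oplus\bar a_0$ and $b_0\oplus\bar b_0$ is at a controlled distance
from a commuting pair. Let $q$ be commuting with
$q\approx b_0\oplus\bar b_0$.

Since $d_e\le d_n$ and $d_e$ takes only the values $0$ and $\infty$,
$$
3d_p\sim3d_{a_0}+3d_{b_0}+3d_e\preceq
\tfrac14d_n+\tfrac12d_n+\tfrac14d_n=d_n .
$$
By Lemma \ref{Lhall}, $n\approx p\oplus p\oplus p\oplus n_1$ with $n_1$
commuting. Write out the first copy of $p$ and regroup:
$$
a\approx b_0\oplus\big[(a_0\oplus\bar a_0)\oplus e\oplus p\oplus p\oplus n_1\big].
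$$
The bracket is at a controlled distance from a commuting pair $n''$. Hence
$$
a\approx b_0\oplus n''\qquad\text{and}\qquad b\approx b_0\oplus n',
$$
and it remains to prove that $n''\approx n'$.

We use the separative cancellation argument (compare \cite{AGOP}). We have
$$
d_q+d_{n''}\sim d_{b_0}+d_a\sim d_{b_0}+d_b\sim d_q+d_{n'} .
$$
Also $d_q\sim2d_{b_0}\preceq2d_p\preceq d_{n''}$. By Lemma \ref{Lhall},
$d_{n''}\sim d_x+d_q$ for some commuting pair $x$. Therefore
$$
2d_{n''}\sim d_x+d_q+d_{n''}\sim d_x+d_q+d_{n'}\sim d_{n''}+d_{n'} .
$$
Since $d_q\preceq d_{n'}$ as well, the same argument gives
$2d_{n'}\sim d_{n''}+d_{n'}$. Thus $d_{n''}\sim d_{n'}$, and Lemma
\ref{Lhall} finishes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TM} and Corollary \ref{CM}}

\begin{proof}
Let $r>\sqrt h+\delta(a,b)+\kappa(a,b)$ and divide both pairs by $r$. By
Lemma \ref{Ldil}, the hypotheses of Theorem \ref{TU} then hold with
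absolute constants. This gives (\ref{eM1}). If $a\approx_\rho b$, then
$\kappa(a,b)\le2\rho$ by (\ref{eind}), and
$\delta(a,b)\le12c_0\max\{\rho,2\sqrt h\}$ by Lemma \ref{Lweyl}. This gives
(\ref{eM2}). The corollary follows, because for discrete pairs $\kappa$ is
$0$ if the indices agree and $\infty$ otherwise.
\end{proof}

\section{Discrete pairs}

\begin{Lem}\label{Lzak}
Let $q_\hbar$ be the commuting pair whose eigenvalues are the points of
$\sqrt{2\pi\hbar}\,\Z^2$, each with multiplicity two. Then
$\dist(\sigma_\hbar\oplus\bar\sigma_\hbar,\,q_\hbar)\le C\sqrt\hbar$, with
$C$ absolute. Consequently $d_{\sigma_\hbar}\sim|\cdot|/(2\pi\hbar)$.
\end{Lem}

\begin{proof}
By scaling we may take $\hbar=1$. Put $\alpha=\sqrt{2\pi}$. The Zak
transform (\cite{Z})
$$
F(u,v)=\alpha^{-1/2}\sum_{j\in\Z}\xi(u+j\alpha)e^{-ij\alpha v}
$$
identifies $L^2(\R)$ with the square integrable sections of a Hermitian
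line bundle $\mathcal L$ over $\R^2/\alpha\Z^2$. These are the functions
with $F(u,v+\alpha)=F(u,v)$ and $F(u+\alpha,v)=e^{i\alpha v}F(u,v)$.
Schwartz functions correspond to smooth sections, and $\sigma_1$ becomes
$(i\partial_v+u,\,-i\partial_u)$. Since $\bar\sigma_1\cong(x,\,i\,d/dx)$,
the substitution $u\mapsto-u$ identifies $\bar\sigma_1$ with
$(i\partial_v-u,\,-i\partial_u)$ on the sections of $\mathcal L^{-1}$.

The bundle $\mathcal L\oplus\mathcal L^{-1}$ has first Chern class zero, so
it has a smooth unitary trivialization over the torus. In it,
$\sigma_1\oplus\bar\sigma_1$ differs from $(i\partial_v,-i\partial_u)$ by
multiplication by bounded matrix functions. The latter pair is $q_1$. The
last statement follows from $2d_{\sigma_1}\sim d_{q_1}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TN}}

\begin{proof}
Rescale so that $h=1$. If $k=0$, apply Lemma \ref{Lzero}. Otherwise, after
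passing to $\bar a$ if necessary, we may assume that $k>0$. Let $V$ be the
$2$-dilation of Lemma \ref{Ldil}. For each $\la$ the kernel of $A-\la$ has
dimension at least $k$. By (\ref{eloc}), its unit vectors satisfy
$\|(N-\la)V\xi\|\le4$. Hence
\begin{equation}\label{eker}
d_a(\Delta(\la,8))\ge\dim\ker(A-\la)\ge k .
\end{equation}
Write $a\approx a_1\oplus n_1$ as in Lemma \ref{Ldig}(i). There is an
absolute $R_1$ such that $d_{n_1}\ge k/M$ on every disc of radius $R_1$. So
$d_{n_1}\ge2k$ on every square of side $\ell=4MR_1$. Put
$C_0=\ell^2/(2\pi)$. Then $k\,d_{q_{C_0}}\preceq d_{n_1}$. By Lemmas
\ref{Lhall} and \ref{Lzak},
$$
a\approx k\sigma_{C_0}\oplus\big[(-k)\sigma_{C_0}\oplus a_1\oplus n_2\big]
$$
for a commuting pair $n_2$, with a constant independent of $k$. By
(\ref{eind}), the bracket is discrete of index $0$. By Lemma \ref{Lzero} it
is within an absolute distance of a commuting pair, which is again
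discrete.
\end{proof}

\noindent{\bf Proof of Corollary \ref{CN}}

\begin{proof}
The pair $k\sigma_\hbar\oplus n$ is discrete of index $k$. By Lemma
\ref{Lzak}, its counting function and $\mu$ dominate each other up to a
finite displacement. Discreteness is preserved by bounded perturbations.
Now apply Corollary \ref{CM}.
\end{proof}

\section{The Heisenberg relation}

In this section constants may depend on the given pair, and $\approx$ and
$\sim$ mean that some finite parameter works. Let $\mathcal I$ be the set
of compact operators with $s_j(K)=O(j^{-1/2})$. An operator $K$ lies in
$\mathcal I$ exactly when there is a constant $C$ such that
\begin{equation}\label{eI}
|\Tr(FK)|\le C\|F\|\sqrt{\rank F}\qquad\text{for all $F$ of finite rank.}
\end{equation}
In particular, a weak average of unitary conjugates of $K$ again lies in
$\mathcal I$.

\begin{Lem}\label{Lapr}
Let $a=(S,T)$ be a pair with bounded commutator $i(1+K)$ on an infinite
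dimensional space, where $K$ is compact. Then the operators $A-\la$ are
semi-Fredholm, with a common index $k\in\{1,2,\dots,\infty\}$. If
$k<\infty$, then $a$ is discrete, and for each $t$ the number of
eigenvalues of $|A-\la|^2$ in $[0,t]$ is bounded independently of $\la$.
\end{Lem}

\begin{proof}
Put $B=A-\la$. By the definition of the commutator,
\begin{equation}\label{eBB}
BB^*=B^*B+2(1+K).
\end{equation}
So $B$ has closed range of finite codimension, and its index
$k\in\Z\cup\{\infty\}$ does not depend on $\la$. Suppose that $k<\infty$.
Then $B^*B$ and $BB^*$ have the same essential spectrum. By (\ref{eBB})
this subset of $[0,\infty)$ equals its translate by $2$, so it is empty.

Let $\nu(t)$ and $\nu_*(t)$ count the eigenvalues of $B^*B$ and $BB^*$
which are at most $t$. Then $\nu(t)=\nu_*(t)+k$ for $t\ge0$. We have
$2(1+K)\ge1$ on a subspace of some finite codimension $l$, so
$\nu_*(t)\le\nu(t-1)+l$. Hence $\nu(t)\le(t+1)(|k|+l)$.

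By (\ref{eBB}) and Ky Fan's minimum principle, the sum of the $j$ smallest
eigenvalues of $BB^*$ exceeds the corresponding sum for $B^*B$ by at least
$2j-2\sum_{i\le j}s_i(K)$. This is positive for large $j$. If $k\le0$, then
$\nu_*\ge\nu$, and the first sum is at most the second. Thus $k\ge1$.
\end{proof}

Call an operator $Z$ between the spaces of two commuting pairs
\emph{smooth} if
$$
(u,v)\mapsto e^{i(uX'+vY')}Ze^{-i(uX+vY)}
$$
is $C^\infty$ in norm. Products, adjoints and holomorphic functions of
smooth operators are smooth, and so are $X'Z-ZX$ and $Y'Z-ZY$. For a finite
set $F\subset\Z^2$, let $\partial F$ be the number of edges of $\Z^2$ with
exactly one end in $F$. The trace estimate in the next lemma is of the kind
used for the real-space Chern number (\cite[Appendix C]{Ki}).

\begin{Lem}\label{Lbd}
Let $q=(X,Y)$ be a lattice pair with uniformly bounded multiplicities.

{\rm (i)} If $B$ is smooth, then
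$\|(1-\chi_F)B\chi_F\|_2^2=O(\partial F)$.

{\rm (ii)} If $B_1$ and $B_2$ are smooth and self-adjoint, then
$$
\Tr\big(\chi_F\,[X+B_1,\,Y+B_2]\,\chi_F\big)=O(\partial F).
$$
\end{Lem}

\begin{proof}
(i) Differentiating twice gives $\|\chi_uB\chi_v\|\le C(1+|u-v|)^{-2}$. The
same bound holds for the Hilbert--Schmidt norm, since the multiplicities
are bounded. For $z\in\Z^2$, there are at most $2|z|\,\partial F$ points
$v\in F$ with $v+z\notin F$. The claim follows, because
$\sum_z|z|(1+|z|)^{-4}<\infty$.

(ii) For a joint eigenvector $\xi$ of $X$ and $Y$, the commutator form has
the value $\langle[B_1,B_2]\xi,\xi\rangle$ at $(\xi,\xi)$. The commutator
of the matrices $\chi_FB_1\chi_F$ and $\chi_FB_2\chi_F$ has trace zero. So
the trace in question equals
$$
\Tr(\chi_FB_1(1-\chi_F)B_2\chi_F)-\Tr(\chi_FB_2(1-\chi_F)B_1\chi_F),
$$
and (i) applies.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TS}}

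\begin{proof}
(1) \emph{Step 1: smoothing.} Put $\Gamma(t)=e^{itT}Se^{-itT}-S$, so that
$\|\Gamma(t)\|\le h|t|$. Let $\psi$ be a Gaussian probability density and
put $S_1=S+\int\psi(t)\Gamma(t)\,dt$. Then
$$
e^{ivT}S_1e^{-ivT}-S_1=\int\psi(t)\big(\Gamma(t+v)-\Gamma(t)\big)\,dt .
$$
This has norm at most $h|v|$ and is $C^\infty$ in norm as a function of
$v$. By (\ref{eduh}), $[S_1,T]=\int\psi(t)e^{itT}[S,T]e^{-itT}dt$. So,
replacing $S$ by $S_1$, we may assume that $\Gamma$ is $C^\infty$ in norm,
and still $K\in\mathcal I$.

Let $k$ be as in Lemma \ref{Lapr}. If $k=\infty$, then $m_a\equiv0$. As in
(\ref{eker}), $d_a$ is then infinite on all discs of some fixed radius. The
same holds for the infinite multiple of $\sigma_1$, and Theorem \ref{TU}
applies. From now on let $k<\infty$. Since $a$ and $k\sigma_1$ are discrete
of index $k$, it suffices by Theorem \ref{TU} to prove that
$d_a\sim k\,d_{\sigma_1}$. The uniqueness of $k$ follows from (\ref{eind}).

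\emph{Step 2: a smooth commuting model.} Let
$b=(S_b,T_b)=a\oplus(-k)\sigma_1$. Its commutator is $i(J+K\oplus0)$, where
$J=1\oplus(-1)$. Let $V$ be its dilation (\ref{eV}), with commuting pair
$n=(X,Y)$, and put $P=VV^*$. The operator $e^{i(uX+vY)}Pe^{-i(uX+vY)}$ has
the kernel
$$
\gamma(s+u)\gamma(t+v)\,e^{itT_b}\,e^{i(s-s')(S_b+\Gamma_b(v))}\,
e^{-it'T_b}\,\gamma(s'+u)\gamma(t'+v),
$$
where $\Gamma_b(v)=e^{ivT_b}S_be^{-ivT_b}-S_b$ is $C^\infty$ in norm. By
Duhamel's formula, each $v$-derivative of the middle exponential is bounded
by a polynomial in $|s-s'|$, locally uniformly in $v$. The factors $\gamma$
are Gaussian, so $P$ is smooth. From (\ref{eV}) we also have
$$
V^*XV=S_b,\qquad V^*YV=T':=\int\gamma(s)^2e^{-isS_b}T_be^{isS_b}\,ds .
$$
Here $T'-T_b$ is bounded. By (\ref{eduh}), $[S_b,T']$ is an average of
conjugates of $[S_b,T_b]$ by unitaries which commute with $J$. Hence
\begin{equation}\label{eJK}
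[S_b,T']=i(J+K'),\qquad K'\in\mathcal I .
\end{equation}

The pair $b$ is discrete of index $0$. By Lemma \ref{Lzero}, $b\approx q$
for a lattice pair $q=(X_q,Y_q)$. The eigenspace of $q$ at $v$ corresponds
to a subspace on which $\|(A_b-v)\xi\|\le C\|\xi\|$. By Lemma \ref{Lapr},
and since $|A_{\bar\sigma_1}-v|^2$ has the simple eigenvalues $2,4,\dots$,
the multiplicities of $q$ are uniformly bounded.

Composing with $V$, we get an isometry $U_0:H_q\to H_n$ with range $PH_n$
and $L(U_0)<\infty$. The operator $(U_0)_R$ of (\ref{eZR}) is smooth, and
it tends to $U_0$ in norm as $R\to\infty$. For large $R$, $Z=P(U_0)_R$ is
therefore a smooth isomorphism of $H_q$ onto $PH_n$. Then
$U=Z(Z^*Z)^{-1/2}$ is a smooth isometry with range $PH_n$. Put $W=U^*V$, a
unitary from $H_b$ onto $H_q$. We have
$$
WS_bW^*=U^*XU=X_q+B_1,\qquad WT'W^*=U^*YU=Y_q+B_2,
$$
where $B_1=U^*(XU-UX_q)$ and $B_2=U^*(YU-UY_q)$ are smooth. Let $\tilde J$
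be the operator $J$ acting pointwise on $H_n=L^2(\R^2,H_b)$. It commutes
with $n$, and $\tilde JV=VJ$. So the projections
$$
p^\pm=\tfrac12W(1\pm J)W^*=\tfrac12U^*(1\pm\tilde J)U
$$
are smooth.

\emph{Step 3: counting.} By (\ref{eI}) and the isoperimetric inequality in
$\Z^2$,
$$
\Tr(\chi_FWK'W^*)=O(\sqrt{\#F})=O(\partial F).
$$
With (\ref{eJK}) and Lemma \ref{Lbd}(ii), this gives
$$
\Tr(\chi_Fp^+)-\Tr(\chi_Fp^-)=O(\partial F).
$$
The restrictions of $W$ to the two summands of $H_b$ are dilations of $a$
and of $(-k)\sigma_1$. Let $d^+$ and $d^-$ be their counting functions.
Thus $d^\pm(F)$ is the number of eigenvalues of $E=\chi_Fp^\pm\chi_F$ which
exceed $1/2$. By Lemma \ref{Lbd}(i),
$$
|d^\pm(F)-\Tr E|\le2\Tr(E-E^2)=2\|(1-\chi_F)p^\pm\chi_F\|_2^2=O(\partial F).
$$
Hence there is a constant $C_1$ such that
\begin{equation}\label{edisc}
|d^+(F)-d^-(F)|\le C_1\,\partial F\qquad\text{for all finite }F\subset\Z^2 .
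\end{equation}

We pass from (\ref{edisc}) to a bounded displacement as in Laczkovich
(\cite{La}). Put $\beta=k/(2\pi)$. By Lemma \ref{Lzak}, there is $\rho$
with $d^-\le_\rho\beta|\cdot|\le_\rho d^-$. Tile the plane by half-open
squares of large integer side $\ell$. Given a bounded Borel set $\Om$, let
$G_0$ be the union of the squares which meet $\Om$. Let $G_1$ be the union
of $G_0$ and the squares which touch it, and let $\nu$ be the number of
squares in $G_1\setminus G_0$. Both $G_0\cap\Z^2$ and $G_1\cap\Z^2$ have at
most $4\ell\nu$ boundary edges.

Each of the $\nu$ squares contains a quarter disc of radius $\ell-\rho$
lying in $G_0^{\ell-\rho}$, and it meets $G_0^\rho$ in area at most
$4\rho\ell$. Also $G_0^\ell\subset G_1$. Therefore
\begin{align*}
d^-(G_1)-d^-(G_0)&\ge\beta\big(|G_0^{\ell-\rho}|-|G_0^\rho|\big)\\
&\ge\beta\nu\big(\tfrac\pi4(\ell-\rho)^2-4\rho\ell\big)\ge4C_1\ell\nu,
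\end{align*}
once $\ell$ is large enough, independently of $\Om$. With (\ref{edisc})
this gives $d^+(G_0)\le d^-(G_1)$ and $d^-(G_0)\le d^+(G_1)$. Since
$\Om\subset G_0$ and $G_1\subset\Om^{3\ell}$, we conclude that
$d_a\sim d^+\sim d^-\sim k\,d_{\sigma_1}$. This proves (1).

\smallskip
(2) Let $e_0,e_1,\dots$ be an orthonormal basis. Define $Ae_0=0$ and
$$
Ae_j=w_je_{j-1},\qquad w_j=\Big(2\sum_{i=1}^j(1+\ep_i)\Big)^{1/2}.
$$
Since $w_j=O(\sqrt j)$, the finitely supported vectors are entire vectors
for the real and imaginary parts of $A$. These parts are therefore
essentially self-adjoint; let $S$ and $T$ be their closures. On finitely
supported vectors, $[S,T]=i(1+K)$ with $Ke_j=\ep_{j+1}e_j$. For such
vectors $\xi$ and $\eta$, comparison of power series gives
$$
\langle e^{isS}T\xi,\eta\rangle-\langle e^{isS}\xi,T\eta\rangle
=-\int_0^s\langle e^{iuS}(1+K)e^{i(s-u)S}\xi,\eta\rangle\,du .
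$$
These vectors form a core for $T$, so $a=(S,T)$ is $(1+\ep_1)$-commuting.
The operator $A_a$ is the closure of the weighted shift $A$. Thus $a$ is
discrete of index $1$, and only $k=1$ could give a finite distance.

The singular values of $A_a$ are $0,w_1,w_2,\dots$, and those of
$A_{\sigma_1}$ are the numbers $\sqrt{2j}$, $j\ge0$. By the minimax
principle, a bounded perturbation moves them by a bounded amount. But
$$
w_j-\sqrt{2j}\ \ge\ \frac{2j\,\ep_j}{w_j+\sqrt{2j}}\ \ge\
\frac{\sqrt j\,\ep_j}{\sqrt{2(1+\ep_1)}},
$$
which is unbounded.
\end{proof}

\end{document}
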